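\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}
\usepackage{hyperref}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\A{\mathcal A}
\def\D{\mathcal D}
\def\N{\mathcal N}
\def\U{\mathcal U}
\def\M{\mathbf M}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}

\title[Scalar curvature and small minimal surfaces]{Metrics of positive scalar curvature and minimal surfaces of bounded area in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed four-manifold with scalar curvature at least $6$ and infinite fundamental group contains a minimal surface, in the sense of varifolds, of area at most $4\pi$. The constant is attained by $S^3\times S^1$. The same bound holds up to dimension seven when the universal cover is large in all but three directions. For these manifolds this confirms, with the best constant, a prediction of Gromov. The main tool is a min-max invariant of the three-sphere in which sweepouts may branch. We show that it is generically the area of a connected minimal surface of index at most one, and we bound it sharply in terms of Perelman's eigenvalue.
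\end{abstract}
\maketitle

\section{Introduction}

A lower bound on the scalar curvature $R$ of a closed three-manifold limits the size of some of its minimal surfaces. If $R\geq 6$, a two-sided stable minimal sphere has area at most $4\pi/3$, see \cite{BBN}. Unstable surfaces come from min-max theory. The \textit{width} $W(g)$ of a metric on $S^3$ is the infimum, over sweepouts by two-spheres, of the area of the largest slice. Marques and Neves \cite{MN} proved that $W(g)\leq 4\pi$ if $R\geq 6$ and $\Ric>0$. Montezuma \cite{Mo} showed that the second hypothesis cannot be dropped: connected sums of round spheres along large binary trees have $R\geq 6$ and unbounded widths.

What survives in these examples is a bound for connected surfaces. Song \cite{Song} proved that every closed three-manifold with $R\geq 6$ contains a minimal surface of area at most $4\pi$. Liokumovich and Maximo \cite{LM} sliced such manifolds into connected surfaces of bounded area and diameter, see also \cite{LW}.

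Gromov \cite{G18, G23} conjectured that in every dimension a manifold with $R\geq 6$ can be sliced into surfaces of bounded area and diameter. He expects, in the closed case, a minimal surface whose area is bounded by a dimensional constant. The diameter part of the conjecture is the subject of the recent preprint \cite{OAI}, which gives no control of area. The area bounds that we know under a scalar curvature hypothesis in dimension four and above concern topologically nontrivial surfaces, see \cite{Zhu, GZ, KS, Stryker}. They say nothing about $S^3\times S^1$, which has no second homology or homotopy to minimize in.

In this work a \textit{minimal surface} in a closed manifold $X$ is a nonzero stationary integral $2$-varifold, which is what min-max theory produces in higher codimension. We write $\A(X)$ for the infimum of the areas of minimal surfaces. It is positive and attained, by the monotonicity formula and Allard's compactness theorem. Our main result is the following:

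\subsection*{Theorem A}
\textit{Let $X$ be a closed Riemannian four-manifold with $R\geq 6$ and infinite fundamental group. Then $X$ contains a minimal surface of area at most $4\pi$.}

\subsubsection*{Remark} The constant is sharp. In the product of the unit three-sphere with a large flat torus, a connected minimal surface of area at most $4\pi$ has bounded diameter. Hence it lifts to $S^3\times\R^k$, where it lies in a slice, and its area is $4\pi$.

\medskip

Theorem A is a case of a more general statement. We say that a metric space \textit{contains large $k$-cubes} if, for every $L$, it receives a continuous map from $[0,1]^k$ under which opposite faces have images at distance at least $L$. Perelman's eigenvalue of a closed connected manifold is
\begin{equation*}
\lambda=\inf\Big\{\int 4|\nabla v|^2+Rv^2 \ : \ \int v^2=1\Big\}\geq \min R .
\end{equation*}

\subsection*{Theorem B}
\textit{Let $X^n$, $4\leq n\leq 7$, be closed and connected with $\lambda(X)\geq 6$. If its universal cover contains large $(n-3)$-cubes, then $\A(X)\leq 4\pi$. The hypothesis on the cover holds in each of the following cases:
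\begin{enumerate}
\item[(i)] $n=4$ and $\pi_1(X)$ is infinite;
\item[(ii)] $n=5$ and $\pi_1(X)$ is not virtually free;
\item[(iii)] $X$ retracts onto a closed $(n-3)$-manifold that admits a metric of nonpositive sectional curvature.
\end{enumerate}}

We do not settle Gromov's conjecture in full. The case of finite fundamental group, including $S^4$, remains open. We also do not construct a slicing, nor prove that the varifold is smooth.

Slicing the universal cover by stable hypersurfaces leads to a three-manifold with $\lambda$ almost $6$, but with no pointwise bound on $R$. The area estimate for index one surfaces used in \cite{LM} is then unavailable, and by \cite{Mo} the width of this three-manifold is useless. We replace the width by a smaller invariant, the \textit{branched width} $w(g)$. Informally, it allows the slices of a sweepout to split and charges each piece separately.

\subsection*{Theorem C}
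\textit{Every metric $g$ on $S^3$ with $\lambda(g)\geq 6$ has $w(g)\leq 4\pi$, with equality for the unit sphere. For any bumpy metric on $S^3$, $w(g)$ is the area of a connected embedded minimal surface of index at most one.}

\medskip

Connectedness is the key point. It implies that $w$ decreases at rate at most $16\pi$ under Ricci flow, and that it is not affected by surgeries. On the other side, if a manifold has no minimal surface of area below $a$, then its $2$-cycles of area below $a$ have canonical fillings. These force $w\geq a$ for every three-sphere that maps into it without increasing area and is nontrivial in real homology.

The rate $16\pi$ and the use of Ricci flow come from \cite{MN}. Filling cycles in the absence of small minimal surfaces is an idea of Nabutovsky and Rotman \cite{NR}. The definition of $w$ is modeled on the tangles of Robertson and Seymour \cite{RS} in graph theory. The slicing by $\mu$-bubbles follows \cite{G23, CL}.

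\subsection*{Organization}
Section \ref{s-tangles} defines the branched width and develops its elementary properties. In Section \ref{s-connected} we realize it by a connected minimal surface. Section \ref{s-upper} contains the upper bound, and Section \ref{s-lower} the lower bound. In Section \ref{s-proof} we prove Theorems A and B.

\section{Tangles and the branched width}\label{s-tangles}

Fix a metric $g$ on $S^3$. A \textit{set} is a set of finite perimeter, up to null sets. We write $P(\Omega)$ for its perimeter and $\mu_\Omega$ for its perimeter measure. A \textit{path} is a family of sets that is continuous in $L^1$, and its \textit{height} is the supremum of $P$ along it. Two sets are \textit{$a$-connected} if they are joined by a path of height less than $a$.

\subsection{Definition} A \textit{tangle of order $a$} is a real function $\tau$ on $\{P<a\}$ such that:
\begin{enumerate}
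\item[(T1)] $\tau(\varnothing)=0$ and $\tau(S^3\setminus\Omega)=1-\tau(\Omega)$;
\item[(T2)] $\tau$ takes the same value on $a$-connected sets;
\item[(T3)] $\tau(\Omega\cup\Omega')=\tau(\Omega)+\tau(\Omega')$ if $\Omega\cap\Omega'=\varnothing$ and $P(\Omega)+P(\Omega')<a$.
\end{enumerate}
The \textit{branched width} $w(g)$ is the supremum of the orders of tangles.

\medskip

For small $a$, the isoperimetric inequality gives a tangle, equal to $0$ on sets of small volume and to $1$ on their complements. A sweepout is a path from $\varnothing$ to $S^3$. Hence $0<w(g)\leq W(g)$. Restricting tangles, we see that
\begin{equation}\label{e-lip}
g'\leq\kappa g \quad\text{implies}\quad w(g')\leq\kappa\, w(g).
\end{equation}
In particular, $w$ is a locally Lipschitz function of the metric.

\subsection{Lemma}\label{l-interp}
\textit{For every $\delta>0$ there is $\varepsilon>0$ such that any two sets with $\vol(\Omega\triangle\Omega')<\varepsilon$ are joined by a path of height at most $\max\{P(\Omega),P(\Omega')\}+\delta$. Moreover, two smooth $a$-connected sets are joined by a path of height less than $a$ along which $\mu_{\Omega_t}$ is weakly continuous.}

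\begin{proof}
Take a triangulation with very small cells. Averaging over its rotations, we may suppose that its $2$-skeleton is null for $\mu_\Omega$ and $\mu_{\Omega'}$, and that it meets $\Omega\triangle\Omega'$ in area at most $C\varepsilon$. Here $C$ depends on the triangulation.

Replace $\Omega$ by $\Omega'$ one cell at a time, beginning with the cells where $\mu_{\Omega'}$ has less mass than $\mu_\Omega$. In each cell, first erase $\Omega$ and then draw $\Omega'$, sweeping by the level sets of a linear function. The perimeter exceeds $\max\{P(\Omega),P(\Omega')\}$ by at most $C\varepsilon$ plus the areas of one cell boundary and one slice of a cell. This proves the first claim.

For the second, approximate finitely many points of the given path by smooth sets, in volume and in perimeter. Join consecutive ones as above, using generic linear functions.
\end{proof}

We call a set \textit{stable} if it is smooth and its boundary, possibly empty, is a stable minimal surface.

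\subsection{Lemma}\label{l-descent}
\textit{Let $\Omega,\Omega'$ be disjoint sets with $P(\Omega)+P(\Omega')<b$. Then there is a path of disjoint pairs $(\Omega_t,\Omega_t')$, with $\sup_t\,(P(\Omega_t)+P(\Omega'_t))<b$, from $(\Omega,\Omega')$ to a pair of stable sets. In particular, every set with $P<b$ is $b$-connected to a stable set.}

\begin{proof}
The map $(E,E')\mapsto(E\setminus E',E'\setminus E)$ is continuous and fixes disjoint pairs. By submodularity of the perimeter, it does not increase $P(E)+P(E')$. So it turns any path of pairs into a path of disjoint pairs.

Minimize $P(E)+P(E')$ among the disjoint pairs that can be reached by paths as in the statement. A minimizing sequence subconverges in $L^1$ to a pair $(E,E')$. This pair can itself be reached, by Lemma \ref{l-interp} and lower semicontinuity.

Suppose a set $\tilde E$ very close to $E$ had smaller perimeter. Then $(\tilde E\setminus E',E'\setminus\tilde E)$ could be reached and would have a smaller sum. Thus $E$ is an $L^1$-local minimizer of the perimeter, and so is $E'$. Both are stable by the regularity theory.
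\end{proof}

Let $\tau$ be a tangle of order $a$. Let $\Omega$ be a smooth set whose boundary components $S_i$ each have area less than $a$. Choose a side $D_i$ of each $S_i$. Then $1_\Omega=c+\sum c_i1_{D_i}$ for unique integers $c,c_i$, and we define
\begin{equation*}
\tau_*(\Omega)=c+\sum c_i\,\tau(D_i).
\end{equation*}
By (T1), this does not depend on the sides chosen. If $P(\Omega)<a$, then $\tau_*(\Omega)=\tau(\Omega)$. Indeed, when $\partial\Omega$ is disconnected, so is $\Omega$ or its complement, and we use (T1), (T3) and induction on the number of boundary components.

\subsection{Lemma}\label{l-extend}
\textit{Let $\tau$ be a tangle of order $a$, and let $b>a$. Suppose that every boundary component of every stable set with $P<b$ has area less than $a$. Suppose also that $\tau_*$ takes the same value on $b$-connected stable sets. Then $\tau$ extends to a tangle of order $b$.}

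\begin{proof}
For $P(\Omega)<b$, put $\hat\tau(\Omega)=\tau_*(E)$, where $E$ is any stable set that is $b$-connected to $\Omega$. By Lemma \ref{l-descent} this is defined and extends $\tau$. Properties (T1) and (T2) are clear.

Along the path of Lemma \ref{l-descent}, the values of $\hat\tau$ on $\Omega_t$, $\Omega_t'$ and $\Omega_t\cup\Omega'_t$ are constant. So it suffices to check (T3) for disjoint stable sets. By the maximum principle, their boundary components are disjoint or equal. Hence their union is stable, and (T3) follows from the linearity of $\tau_*$.
\end{proof}

The last lemma of this section moves tangles between manifolds.

\subsection{Lemma}\label{l-transfer}
\textit{Let disjoint spheres of total area $\varepsilon$ cut $(S^3,g)$ into pieces $Q_i$. Suppose each $Q_i$ embeds isometrically in a sphere $(S^3,g_i)$. Then $w(g)\leq\max_i w(g_i)+2\varepsilon$.}

\begin{proof}
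Let $\tau$ be a tangle of order $a>2\varepsilon$. By (T3), $\sum\tau(Q_i)=1$, so some piece $Q=Q_i$ has $\tau(Q)\neq0$. For sets in $(S^3,g_i)$ with $P<a-2\varepsilon$, define $\tau'(\Omega)=\tau(\Omega\cap Q)/\tau(Q)$.

Since $P(\Omega\cap Q)\leq P(\Omega)+\varepsilon$, properties (T2) and (T3) hold for $\tau'$. The complement of $\Omega\cap Q$ in $(S^3,g)$ is the disjoint union of $Q\setminus\Omega$ and $S^3\setminus Q$. Therefore $1-\tau(\Omega\cap Q)=\tau(Q\setminus\Omega)+1-\tau(Q)$, which is (T1) for $\tau'$.
\end{proof}

\section{The branched width is the area of a connected surface}\label{s-connected}

In this section minimal surfaces are smooth, closed and embedded in $S^3$, hence two-sided. Metrics are of class $C^q$, for a fixed large $q$. A metric is \textit{nondegenerate} if none of its minimal surfaces has a nontrivial Jacobi field. Smooth bumpy metrics are nondegenerate and dense \cite{White}. We use the following known results.

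\begin{enumerate}
\item[(M1)] (Zhou \cite[Theorem 4.1]{Zhou}.) Let $g$ be smooth and bumpy, and let $\Omega_0,\Omega_1$ be smooth sets. Put $L=\inf\{a:\Omega_0,\Omega_1 \text{ are $a$-connected}\}$. If $L>\max P(\Omega_i)$, then $L$ is the total area, without multiplicities, of a disjoint family of connected minimal surfaces of index at most one. (By Lemma \ref{l-interp} and the contractibility of the space of sets, $L$ is the width of the relative homotopy class considered there.)

\item[(M2)] (Sharp's compactness theorem \cite{Sharp} and the implicit function theorem.) Let $g$ be nondegenerate and $\Lambda>0$. There are a neighborhood $\U$ of $g$ and finitely many distinct families $S_j(g')$, $g'\in\U$, of connected minimal surfaces of index at most one, depending differentiably on $g'$. They include every such surface of $g'$ with area at most $\Lambda$.

\item[(M3)] (White's structure theorem and the Sard--Smale theorem, as in \cite[Lemma 2]{MNS}.) Every smooth path of metrics can be approximated in $C^1$ by a path $\tilde g_t$ that is nondegenerate for almost every $t$.

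\item[(M4)] (\cite[Proposition A.1]{MN}.) A connected minimal surface $S$ of genus $\gamma$ and index at most one has $\int_S(\Ric(\nu,\nu)+|A|^2)\leq8\pi\lfloor(\gamma+3)/2\rfloor$.

\item[(M5)] (Schoen--Yau, see \cite[Section 2.1]{LM}.) Let a compact connected stable minimal surface with boundary lie in a region where $R\geq\sigma>0$. Then each of its points is within intrinsic distance $2\pi\sqrt{2/(3\sigma)}$ of the boundary.
\end{enumerate}

\subsection{Theorem}\label{t-connected}
\textit{Let $g$ be nondegenerate and $\Lambda=w(g)+2$. If $\U$ in {\rm (M2)} is small enough, then for every $g'\in\U$ the number $w(g')$ is the area of one of the surfaces $S_j(g')$.}

\begin{proof}
Shrink $\U$ so that $w<\Lambda-1$ on it. By the maximum principle, we may also suppose that whether two of the $S_j$ intersect does not depend on $g'$. For each family $I$ of pairwise disjoint $S_j$, possibly empty, let $A_I(g')$ be its total area. We call these numbers the \textit{critical values} of $g'$.

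\smallskip
\textit{Step 1: if $b<\Lambda$ and $[a,b)$ contains no critical value of $g'$, then every tangle $\tau$ of order $a$ extends to order $b$.}

The perimeter of a stable set with $P<b$ is a critical value, so it is less than $a$. Let two stable sets be $b$-connected, and let $L<b$ be as in (M1). If $L\geq a$, then $L$ is a critical value. This follows from (M1) for bumpy metrics near $g'$, and then for $g'$ by continuity. Hence $L<a$, and $\tau_*=\tau$ agrees on the two sets. Lemma \ref{l-extend} applies.

In particular, $w(g')$ is a critical value of $g'$.

\smallskip
\textit{Step 2: setting up a contradiction.}

If $I\neq I'$, then $A_I-A_{I'}$ has nonzero differential. To see this, change the metric conformally near a point that lies on only one surface of $I\cup I'$, chosen in $I\triangle I'$. So the critical values are distinct on an open dense subset of $\U$. By continuity it suffices to treat a metric in this subset, which we now call $g$.

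Write $w=w(g)=A_I(g)$, and let $\Sigma$ be the union of the surfaces in $I$. Suppose that $\Sigma$ is disconnected. We will construct a tangle of order greater than $w$.

Choose a connected surface $F$, parallel to a component of $\Sigma$, with components of $\Sigma$ on both sides. Let $B=F\times(-1,1)$ be a collar whose closure misses $\Sigma$. Let $E_s$ be the side of $F_s=F\times\{s\}$ that grows with $s$. Put $a_0=0$, $a_1=|\Sigma\cap E_0|$ and $a_2=w-a_1$.

Choose smooth functions $\chi_0,\chi_1,\chi_2$ with values in $[0,1]$ and locally constant near $\Sigma$, such that
\begin{equation*}
\chi_0=1 \text{ on } B,\quad \chi_1=1\text{ on }E_0\cup B,\quad \chi_2=1\text{ on }(S^3\setminus E_0)\cup B,\quad \int_\Sigma\chi_i=a_i .
\end{equation*}
Fix $0<c<\min\{a_1,a_2,1\}/10$ such that $w$ is the only critical value in $[w-3c,w+3c]$. Fix a tangle $\tau$ of order $w-c$.

For $\kappa\in[0,2k]^3$, let $g_\kappa=(1-\sum\kappa_i\chi_i)g$. The surface $\Sigma$ is minimal for $g_\kappa$. Its area and the perimeter in this metric are
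\begin{equation*}
w_\kappa=w-\sum\kappa_ia_i,\qquad P_\kappa(\Omega)=P(\Omega)-\sum\kappa_i\int\chi_i\,d\mu_\Omega .
\end{equation*}
Take $k>0$ so small that two things hold. First, $w_\kappa$ is the only critical value of $g_\kappa$ in $[w-2c,w+2c]$, and $w_\kappa>w-c$. Second, $\tau$ restricts to a tangle of order $w-2c$ for $g_\kappa$. By Step 1, this restriction extends to a tangle $\tau_\kappa$ of order $w_\kappa$ for $g_\kappa$.

\smallskip
\textit{Step 3: sets whose perimeter is distributed differently from $\Sigma$.}

For fixed $\Omega$, the parameters $\kappa$ with $P_\kappa(\Omega)<w_\kappa$ form a convex set. On it, $\tau_\kappa(\Omega)$ is locally constant. Indeed, by Lemma \ref{l-descent}, a path of $g_\kappa$-height less than $w_\kappa$ joins $\Omega$ to a set with $P_\kappa<w-2c$, and the same path serves for nearby $\kappa$. So $\tau_\kappa(\Omega)$ has a single value, which we call $\tau^\flat(\Omega)$. This defines $\tau^\flat$ on
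\begin{equation*}
\D=\{\Omega:\ P_\kappa(\Omega)<w_\kappa\text{ for some }\kappa\in[0,k]^3\}.
\end{equation*}

\smallskip
\textit{Step 4: the remaining sets.}

For small $e>0$, let
\begin{equation*}
\N=\Big\{\Omega:\ \int\chi_i\,d\mu_\Omega<a_i+e\ \text{ for } i=0,1,2\Big\}.
\end{equation*}
Let $0<\delta<\min\{ke,c\}$. If $P(\Omega)<w+\delta$ and $\Omega\notin\D$, then taking $\kappa$ with one entry equal to $k$ and the others zero gives $\int\chi_i\,d\mu_\Omega\leq a_i+\delta/k$. Thus
\begin{equation*}
\{P<w+\delta\}\subset\D\cup\N .
\end{equation*}

Let $\Omega\in\N$ and $p=\mu_\Omega(B)<e$. By the relative isoperimetric inequality in $B$, either $\Omega$ or its complement has volume at most $Cp^{3/2}$ in $B$. Suppose it is $\Omega$. Then the traces of $\Omega$ on $F_s$ have area at most $Ce$ for all $|s|\leq1/2$. For some such $s$, the trace has area at most $Cp^{3/2}$ and $\mu_\Omega(F_s)=0$.

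If $e$ is small, $\Omega\cap E_s$ and $\Omega\setminus E_s$ both have perimeter less than $w-2c$, for all $|s|\leq1/2$. We define
\begin{equation*}
\tau^\sharp(\Omega)=\tau(\Omega\cap E_s)+\tau(\Omega\setminus E_s).
\end{equation*}
By (T2), this does not depend on $s$, and it is constant along paths in $\N$. If instead the complement is small in $B$, we put $\tau^\sharp(\Omega)=1-\tau^\sharp(S^3\setminus\Omega)$.

We claim that $\tau^\sharp=\tau^\flat$ on $\D\cap\N$. We may suppose that $\Omega$ is small in $B$. Choose $\kappa\in[0,k]^3$ with $P_\kappa(\Omega)<w_\kappa$, and let $\kappa'$ be obtained by adding $k$ to $\kappa_0$. Then $w_{\kappa'}=w_\kappa$. For the good value of $s$,
\begin{equation*}
P_{\kappa'}(\Omega\cap E_s)+P_{\kappa'}(\Omega\setminus E_s)\leq P_\kappa(\Omega)-kp+2Cp^{3/2}<w_{\kappa'},
\end{equation*}
provided $2Ce^{1/2}\leq k$. The claim is now (T3) for $\tau_{\kappa'}$.

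\smallskip
\textit{Step 5: conclusion.}

The functions $\tau^\flat$ and $\tau^\sharp$ combine into one function on $\{P<w+\delta\}$. Along a path with weakly continuous perimeter measure, membership in $\D$ and in $\N$ are open conditions. So this function is constant along such paths.

On stable sets it equals $\tau_*$. Indeed, a stable set with $P<w+\delta$ either has $P<w-3c$ or has boundary $\Sigma$, and in the second case $\tau^\sharp=\tau_*$ by construction. In both cases its boundary components have area less than $w-c$. By Lemmas \ref{l-interp} and \ref{l-extend}, $\tau$ extends to order $w+\delta$. This is a contradiction, so $\Sigma$ is connected.
\end{proof}

\subsection{Corollary}\label{c-variation}
\textit{The following hold for smooth metrics on $S^3$.
\begin{enumerate}
\item[(a)] If $R\geq\sigma>0$, then $w\leq32\pi/\sigma$.
\item[(b)] Along a smooth Ricci flow, $w(g_t)+16\pi t$ is nondecreasing.
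\item[(c)] Let $g_t$ be a smooth path of metrics that does not vary outside a compact set $\Gamma$. Suppose that, for all $t$, $R\geq\sigma>0$ within distance $40\sigma^{-1/2}$ of $\Gamma$. Then $\max\{w(g_t),64\pi/\sigma\}$ is constant.
\end{enumerate}}

\begin{proof}
Let $S$ be as in (M4). The Gauss equation reads $R=2K_S+2\Ric(\nu,\nu)+|A|^2$. With (M4) and Gauss--Bonnet, it gives
\begin{equation}\label{e-hersch}
\int_S R\leq32\pi,\qquad \int_S\big(R-\Ric(\nu,\nu)\big)\leq16\pi,
\end{equation}
for every genus. Part (a) follows from Theorem \ref{t-connected} by approximation.

For (b) and (c), replace $g_t$ by an $\varepsilon$-close path $\tilde g_t$ as in (M3). For almost every $t$, the metric $\tilde g_t$ is nondegenerate and the Lipschitz function $w(\tilde g_t)$ is differentiable. By Theorem \ref{t-connected}, a single family $S_j$ realizes $w$ along a sequence of times tending to $t$. So there is a connected minimal surface $S$ of index at most one with
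\begin{equation*}
w(\tilde g_t)=|S|,\qquad \frac{d}{dt}w(\tilde g_t)=\frac12\int_S{\rm tr}_S\,\partial_t\tilde g_t .
\end{equation*}
In case (b), the derivative is at least $-16\pi-C\varepsilon$ by (\ref{e-hersch}). Integrate and let $\varepsilon\to0$.

In case (c), $\tilde g_t$ has $R\geq\sigma/2$ on the $39\sigma^{-1/2}$-neighborhood of $\Gamma$. Suppose $S$ meets $\Gamma$ and leaves this neighborhood. Consider the intrinsic balls of radius $9\sigma^{-1/2}$ about a point of $S\cap\Gamma$ and about a point of $S$ at distance $20\sigma^{-1/2}$ from $\Gamma$. They are disjoint, so one of them is stable. This contradicts (M5).

Hence either $S$ lies in the neighborhood, and then $|S|\leq64\pi/\sigma$ by (\ref{e-hersch}), or $S$ misses $\Gamma$, and then the derivative is $O(\varepsilon)$. Again integrate and let $\varepsilon\to0$.
\end{proof}

\section{Upper bounds on the branched width}\label{s-upper}

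\subsection{Ricci flow with surgery}
We use Perelman's theorem \cite[Sections 4 and 5]{Perelman}, see also \cite{KL}, in the following form. Given $(S^3,g)$, there are constants $C_0,r_0>0$ with this property. For every small $\delta>0$ there is a Ricci flow with surgery on $[0,1/4]$ that starts at $g$ and has finitely many surgery times. Its time slices are finite, possibly empty, unions of three-spheres, and it satisfies:
\begin{enumerate}
\item[(R1)] $\Ric\geq-C_0(1+\max\{R,0\})$, and $|\nabla R|\leq C_0R^{3/2}$ wherever $R\geq r_0^{-2}$.
\item[(R2)] At a surgery time $T$ there is a compact region $Z$, possibly empty, bounded by the central spheres of disjoint $\delta$-necks. As $t\uparrow T$, the metrics $g(t)$ converge smoothly near $Z$ and on the necks. For $t$ close to $T$ we have $R\geq\delta^{-1}$ outside $Z$. The new time slice is $Z$, with the limit metric, together with balls attached along $\partial Z$ on which $R\geq\delta^{-1}$.
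\end{enumerate}
Each neck has a scale $h\leq\delta$. After multiplication by $h^{-2}$, it is $\delta$-close in $C^2$ to the cylinder $S^2\times(-1/\delta,1/\delta)$ of scalar curvature $1$. The half $s\leq0$ lies in $Z$.

Let $w(t)$ be the largest branched width of a component at time $t$, and let it be zero if the slice is empty. At surgery times we use the new slice.

\subsection{Lemma}\label{l-surgery}
\textit{At a surgery time $T$, $\limsup_{t\uparrow T}w(t)\leq\max\{w(T),C\delta\}$, where $C$ is universal.}

\begin{proof}
In each neck, deform the metric inside $S^2\times[-300,-200]$ in three stages. First interpolate linearly to make a middle portion exactly cylindrical. Then stretch this portion. Finally, let its radius decrease slowly and increase again, so that it contains a very thin round cylinder. The scalar curvature on the neck stays above $h^{-2}/2$ throughout.

Perform this deformation both on the new slice and on the slice at a time $t$ just before $T$. By Corollary \ref{c-variation}(c), it does not change $\max\{w,C\delta\}$ for any component.

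Cut the deformed slice at time $t$ along the middle spheres of the thin cylinders. Their total area $\varepsilon$ is as small as we please. The pieces contained in $Z$ also lie in the deformed new slice, and the two metrics on them agree up to a factor that tends to $1$ as $t\uparrow T$. Each of the other pieces has $R\geq\delta^{-1}$. Capping its thin cylinders gives a three-sphere with $R\geq\delta^{-1}/2$, whose branched width is at most $C\delta$ by Corollary \ref{c-variation}(a). Now apply Lemma \ref{l-transfer} and (\ref{e-lip}), and let $t\uparrow T$ and $\varepsilon\to0$.
\end{proof}

Next we carry the bound on $\lambda$ through the surgeries. We do so with a weight that evolves forward in time; a similar evolution is used in \cite{Streets}. Recall that $\lambda\geq\sigma$ if and only if some $u>0$ satisfies $-4\Delta u+Ru\geq\sigma u$. Writing $u=e^{-f/2}$, this says that
\begin{equation*}
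R_f:=R+2\Delta f-|\nabla f|^2\geq\sigma .
\end{equation*}

\subsection{Lemma}\label{l-lambda}
\textit{Let $\lambda(g)\geq6$ and $T_1<1/4$. If $\delta$ is small enough, every component at every time $t\leq T_1$ has $\lambda\geq p(t):=6/(1-4t)$.}

\begin{proof}
Start with a function $f$ such that $R_f\geq6$. Between surgeries, solve $\partial_tf=\Delta f+\beta f$ with $\beta=2p/3$. Under Ricci flow,
\begin{align*}
(\partial_t-\Delta)R&=2|\Ric|^2,\\
(\partial_t-\Delta)\Delta f&=2\langle\Ric,\nabla^2f\rangle+\beta\Delta f,\\
(\partial_t-\Delta)|\nabla f|^2&=-2|\nabla^2f|^2+2\beta|\nabla f|^2 .
\end{align*}
With $y=R+\Delta f$, we obtain
\begin{equation*}
(\partial_t-\Delta)R_f=2|\Ric+\nabla^2f|^2+2\beta(R_f-y)\geq\tfrac23y^2-2\beta y+2\beta R_f\geq2\beta R_f-\tfrac32\beta^2 .
\end{equation*}
Since $p'=2p^2/3$, this gives $(\partial_t-\Delta)(R_f-p)\geq2\beta(R_f-p)$. So $R_f\geq p$ is preserved. By the maximum principle, $(1-4t)\sup|f|$ does not increase.

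We will extend $f$ across the $j$-th surgery so that $R_f\geq p$ still holds and $\sup|f|$ grows by at most $2^{-j}$. Then $\sup|f|\leq(\sup|f(0)|+1)/(1-4T_1)$ at all times up to $T_1$, independently of $\delta$.

At the surgery time, $f$ has a smooth limit on $Z$, by interior parabolic estimates. Let $m=\sup|f|$, $u=e^{-f/2}$ and $\varepsilon=2^{-j-2}$. On each half neck choose $v=v(s)>0$ such that $|v'|+|v''|\leq v/100$, such that $v=e^{-m/2}/(1+\varepsilon)$ for $s\geq-1$, and such that $v>2e^{m/2}$ at some $s=-\ell$. This is possible with $\ell\leq C(m+1)$, which is less than $1/\delta$ if $\delta$ is small. Extend $v$ as a constant over the attached ball. For small $\delta$ we have $-4\Delta v+Rv\geq pv$ on the half neck and on the ball.

Let $\phi$ be a smooth probability density with mean $1$, supported in $[(1+\varepsilon)^{-1},1+\varepsilon]$. On $-\ell\leq s\leq0$, replace $u$ by
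\begin{equation*}
\int\min\{u,xv\}\,\phi(x)\,dx .
\end{equation*}
This is a smooth, concave, nondecreasing and $1$-homogeneous function of $(u,v)$. Hence it is again a supersolution. It equals $u$ near $s=-\ell$ and $v$ near $s=0$, so it extends over the ball. Its values lie in $[e^{-m/2}(1+\varepsilon)^{-2},e^{m/2}]$, so $\sup|f|$ grows by at most $4\varepsilon$.
\end{proof}

\subsection{Theorem}\label{t-upper}
\textit{If $g$ is a metric on $S^3$ with $\lambda(g)>0$, then $w(g)\leq24\pi/\lambda(g)$.}

\begin{proof}
Scale so that $\lambda(g)=6$, and fix a small $r\leq r_0$. Suppose a point in some time slice has $R\leq r^{-2}$. By (R1), we have $R\leq4r^{-2}$ and $\Ric\geq-5C_0r^{-2}$ on the ball of radius $r/C_0$ about it. Testing with a cutoff of the distance function and using the Bishop--Gromov inequality, we find that this component has $\lambda\leq C_1r^{-2}$. The constant $C_1$ does not depend on $\delta$.

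Choose $T_1<1/4$ with $p(T_1)>C_1r^{-2}$. Then choose $\delta\leq r^2$ as in Lemma \ref{l-lambda}. At a regular time $t$ slightly below $T_1$, every point has $R>r^{-2}$. Hence $w(t)\leq32\pi r^2$ by Corollary \ref{c-variation}(a).

By Corollary \ref{c-variation}(b) and Lemma \ref{l-surgery}, the function $\max\{w(t),C\delta\}+16\pi t$ is nondecreasing. Therefore $w(g)\leq4\pi+C'r^2$ with $C'$ universal. Let $r\to0$.
\end{proof}

\section{Lower bounds on the branched width}\label{s-lower}

Let $Y$ be a closed Riemannian manifold. We consider integral $2$-cycles in $Y$, with the flat topology and the mass $\M$. A continuous path of cycles sweeps out a $3$-chain, its \textit{track}. It is obtained by adding the isoperimetric fillings of consecutive differences along a fine partition, and it is well defined up to boundaries \cite{A62}. We use two facts of Almgren--Pitts theory, valid in any codimension \cite{A62, A65, Pitts}.

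\begin{enumerate}
\item[(A1)] Given $L,\delta>0$, any two sufficiently close cycles of mass at most $L$ are joined by a path of cycles of mass at most $L+\delta$.
\item[(A2)] If a loop of cycles based at $0$ has masses at most $L$, and its track is nonzero in $H_3(Y;\Z)$, then $\A(Y)\leq L$.
\end{enumerate}

We say that a smooth map $F$ has \textit{area dilation at most $\kappa$} if $|\Lambda^2dF|\leq\kappa$ everywhere.

\subsection{Proposition}\label{p-lower}
\textit{Let $F:(S^3,g)\to Y$ have area dilation at most $\kappa$, and suppose $F_*[S^3]\neq0$ in $H_3(Y;\R)$. Then $\A(Y)\leq\kappa\,w(g)$.}

\begin{proof}
Put $a=\A(Y)$, and let $z$ be a cycle with $\M(z)<b\leq a$. Minimize the mass among the cycles joined to $z$ by paths with $\sup\M<b$. By compactness and (A1), a minimizer exists and is a local minimizer in the flat topology. So it is stationary. Its mass is less than $\A(Y)$, so it is zero. Thus $z$ is joined to $0$ by paths whose masses exceed $\M(z)$ by as little as we wish.

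Choose a closed $3$-form $\eta$ with $\int_{S^3}F^*\eta=1$. For $\M(z)<a$, let $\theta(z)$ be the integral of $\eta$ over the track of a path from $0$ to $z$ with $\sup\M<a$. By (A2), this does not depend on the path. Clearly $\theta(-z)=-\theta(z)$. If $\M(z)+\M(z')<a$, then contracting the two cycles one after the other shows that $\theta(z+z')=\theta(z)+\theta(z')$.

For $P(\Omega)<a/\kappa$, define
\begin{equation*}
\tau(\Omega)=\int_\Omega F^*\eta-\theta(F_\#\partial\Omega).
\end{equation*}
The properties of $\theta$ give (T1) and (T3). For a path of sets $\Omega_t$, the track of $F_\#\partial\Omega_t$ is $F_\#(\Omega_1-\Omega_0)$, which gives (T2). So $\tau$ is a tangle of order $a/\kappa$.
\end{proof}

Taking $F$ to be the identity of the unit sphere gives $w\geq4\pi$. Together with Theorems \ref{t-connected} and \ref{t-upper}, this proves Theorem C.

To pass from $S^3$ to other three-manifolds, we use the standard stability inequality for weighted $\mu$-bubbles.

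\subsection{Lemma}\label{l-bubble}
\textit{Let $u>0$ satisfy $-4\Delta u+Ru\geq\sigma u$. Let $\Sigma$ be a closed connected two-sided hypersurface that is a stable critical point of $\int_{\partial\Omega}u^2-\int_\Omega hu^2$. Then $H+2\partial_\nu\log u=h$, and}
\begin{equation*}
\lambda(\Sigma)\geq\sigma+\inf_\Sigma\,(h^2-2|\nabla h|).
\end{equation*}

\begin{proof}
Write $u^2=e^{-f}$. The first variation gives $H-\partial_\nu f=h$. The second variation gives
\begin{equation*}
\int_\Sigma u^2|\nabla\varphi|^2\geq\int_\Sigma u^2\big(|A|^2+\Ric(\nu,\nu)+\nabla^2f(\nu,\nu)+\partial_\nu h\big)\varphi^2 .
\end{equation*}
Let $R_f^\Sigma$ be the quantity $R_f$ computed intrinsically on $\Sigma$. By the Gauss equation,
\begin{equation*}
2\big(|A|^2+\Ric(\nu,\nu)+\nabla^2f(\nu,\nu)\big)=R_f-R_f^\Sigma+|A|^2+h^2 .
\end{equation*}
For $v=u\varphi$, integration by parts now gives
\begin{equation*}
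\int_\Sigma4|\nabla v|^2+R^\Sigma v^2=\int_\Sigma u^2\big(4|\nabla\varphi|^2+R_f^\Sigma\varphi^2\big)\geq\int_\Sigma(\sigma+h^2-2|\nabla h|)v^2 . \qedhere
\end{equation*}
\end{proof}

The next lemma removes a handle. Its collars are similar to those of Mantoulidis and Schoen \cite{MS}.

\subsection{Lemma}\label{l-handle}
\textit{Let $N^3$ be closed, connected and oriented, with $\lambda(N)\geq\sigma>0$ and $b_1(N)>0$. Let $F:N\to Y$ have area dilation at most $\kappa$, where $8\pi\kappa/\sigma<\A(Y)$. Then $N=N'\#(S^2\times S^1)$, and for every $\varepsilon>0$ there are a metric on $N'$ with $\lambda\geq\sigma-\varepsilon$ and a map $F':N'\to Y$ of area dilation at most $\kappa+\varepsilon$, such that $F'_*[N']=F_*[N]$.}

\begin{proof}
We may suppose that $(\kappa+\varepsilon)8\pi/\sigma<\A(Y)$. Let $u>0$ be the first eigenfunction of $-4\Delta+R$. Minimize $\int u^2$ in a nonzero class of $H_2(N;\Z)$. Let $(S,\gamma)$ be a nonseparating component of the minimizer. By Lemma \ref{l-bubble} with $h=0$, we have $\lambda(S)\geq\sigma$. Testing with a constant shows that $S$ is a sphere and $|S|\leq8\pi/\sigma$.

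\textit{The metric.} Cut $N$ along $S$ to obtain $Q$. Since $H+2\partial_\nu\log u=0$ on $\partial Q$, the substitution $v=u\varphi$ gives, for all $v$,
\begin{equation}\label{e-robin}
\int_Q\big(4|\nabla v|^2+Rv^2\big)+2\int_{\partial Q}Hv^2\geq\sigma\int_Qv^2 .
\end{equation}
Write $\gamma=e^{2\psi}\gamma_0$, where $\gamma_0$ is round with scalar curvature $\sigma$. The condition $\lambda(e^{2\psi}\gamma_0)\geq\sigma$ says that, with respect to $\gamma_0$,
\begin{equation*}
\int4|\nabla v|^2+(\sigma-2\Delta\psi)v^2\geq\sigma\int e^{2\psi}v^2\quad\text{for all }v.
\end{equation*}
This condition is convex in $\psi$ and holds for $\psi=0$. So it holds for all the metrics $e^{2x\psi}\gamma_0$, $0\leq x\leq1$.

To each component of $\partial Q$ attach a collar $S\times[0,2L]$ with metric $dt^2+\gamma_t$. Take $\gamma_t=\gamma$ for $t\leq L$, and afterwards let $\gamma_t$ move slowly to $\gamma_0$ along the above path. Close the collar with a hemisphere. The scalar curvature of the collar differs from that of $\gamma_t$ by $O(L^{-2})$. So the attached balls satisfy (\ref{e-robin}) with $H=0$ and with $\sigma-O(L^{-2})$ in place of $\sigma$.

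Smooth the junctions by mollifying in the normal direction, as in \cite{Miao}. The metrics converge uniformly. In the shrinking strips around the junctions, their scalar curvatures are a bounded term plus $2H$ times an approximate delta function. By the trace inequality, $\lambda\geq\sigma-\varepsilon$ once $L$ is large and the strips are thin.

\textit{The map.} The map $F|_S$ has area at most $\kappa|S|$. In the conformal class of $F^*g_Y+\varepsilon'\gamma$, with $\varepsilon'$ small, its energy is less than $b:=(\kappa+\varepsilon/2)|S|<\A(Y)$. The same is true of the Sacks--Uhlenbeck energy $E_\alpha=\frac12\int((1+|dF|^2)^\alpha-1)$, for $\alpha>1$ close to $1$.

By the Palais--Smale condition, the component of $\{E_\alpha<b\}$ that contains $F|_S$ contains a critical point. If these critical points were nonconstant for a sequence $\alpha\to1$, they would produce a branched minimal sphere of area at most $b$, by \cite{SU}. This is impossible. So there is a smooth homotopy $F_x$ from $F|_S$ to a constant, through maps of area less than $b$.

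Choose smooth area forms $\omega_x$ of total area $b$ that dominate the Jacobians of $F_x$, with $\omega_0=(\kappa+\varepsilon/2)\,dA_\gamma$. By Moser's theorem there is an isotopy $\phi_x$, starting at the identity, with $\phi_x^*\omega_x=\omega_0$. The maps $F_x\circ\phi_x$ then have area dilation at most $\kappa+\varepsilon/2$.

Run this homotopy over $S\times[0,L]$ in both collars, and extend by a constant. Reparametrize the normal coordinate slightly near $\partial Q$ to make the map smooth. For large $L$, the resulting map $F'$ has area dilation at most $\kappa+\varepsilon$. The two collars carry the same homotopy with opposite orientations, so $F'_*[N']=F_*[N]$.
\end{proof}

\subsection{Theorem}\label{t-three}
\textit{Let $N^3$ be closed, connected and oriented, with $\lambda(N)\geq\sigma>0$. Let $F:N\to Y$ have area dilation at most $1$, and suppose $F_*[N]\neq0$ in $H_3(Y;\R)$. Then $\A(Y)\leq24\pi/\sigma$.}

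\begin{proof}
Suppose $\A(Y)>24\pi/\sigma$. If $u$ is the first eigenfunction, the metric $u^2g$ has positive scalar curvature. By Perelman's classification, $N$ has a finite cover with free fundamental group. The hypotheses pass to this cover.

Applying Lemma \ref{l-handle} finitely many times, we reach a simply connected manifold, which is $S^3$. It has $\lambda\geq\sigma-\varepsilon$ and a map to $Y$ of area dilation at most $1+\varepsilon$ that is nontrivial in real homology. By Proposition \ref{p-lower} and Theorem \ref{t-upper},
\begin{equation*}
\A(Y)\leq(1+\varepsilon)\,\frac{24\pi}{\sigma-\varepsilon}.
\end{equation*}
For small $\varepsilon$ this is a contradiction.
\end{proof}

\section{Minimal surfaces in higher dimensions}\label{s-proof}

Let $(X^n,g)$ be as in Theorem B, let $\tilde X$ be its universal cover, and put $k=n-3$. We first find three-manifolds in $\tilde X$ that cannot be filled nearby.

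\subsection{Lemma}\label{l-slice}
\textit{Given $\ell,\varepsilon>0$, there are a closed connected oriented three-manifold $N\subset\tilde X$ with $\lambda(N)\geq6-\varepsilon$, and a compact smooth domain $K$ containing the $\ell$-neighborhood of $N$, such that $[N]\neq0$ in $H_3(K;\R)$.}

\begin{proof}
Let $\xi:[0,1]^k\to\tilde X$ have opposite faces at distance at least $L$, with $L$ large. Let $\rho_i$ be a smooth function with $|\nabla\rho_i|\leq2$ that is within $1$ of the distance to $\xi(\{x_i=0\})$. Each $\rho_i$ is proper. Put $\rho=(\rho_1,\ldots,\rho_k)$ and $U=\rho^{-1}((1,L-1)^k)$.

The boundary of the cube misses $U$, and $\rho\circ\xi$ has degree one over $(1,L-1)^k$. So a regular fiber of $\rho$ in $U$ has intersection number $\pm1$ with $\xi$. Hence it is nonzero in $H_3(U;\R)$.

Start with $\Sigma_0=\tilde X$, weighted by the lift of the first eigenfunction of $X$. Suppose $\Sigma_{j-1}$ and its weight $u$ are given. Choose regular values $a,b$ of $\rho_j|_{\Sigma_{j-1}}$ close to $L/3$ and $2L/3$. On the compact band between them, put
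\begin{equation*}
h=-\frac{4\pi}{b-a}\tan\Big(\frac{\pi}{b-a}\Big(\rho_j-\frac{a+b}2\Big)\Big).
\end{equation*}
Then $h^2-2|\nabla h|\geq-16\pi^2/(b-a)^2$.

Since $n\leq7$, the functional of Lemma \ref{l-bubble} has a minimizer with smooth boundary $\Sigma_j$ in the interior of the band, homologous there to a level set of $\rho_j$, see \cite{G23, CL}. By Lemma \ref{l-bubble}, each step lowers the bound on $\lambda$ by $O(L^{-2})$. We weight each component of $\Sigma_j$ by its first eigenfunction and continue.

After $k$ steps we obtain a closed oriented three-manifold $\Sigma_k$ whose components have $\lambda\geq6-O(L^{-2})$. Intersecting the $j$-th homology with generic central level sets of $\rho_{j+1},\ldots,\rho_k$, we see that $\Sigma_k$ is homologous in $U$ to a fiber of $\rho$. So some component $N$ is nonzero in $H_3(U;\R)$. Its distance from $\tilde X\setminus U$ is at least $L/10$. Take $L$ large and choose $K\subset U$.
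\end{proof}

\subsection{Proof of Theorem B}
Take $N_\ell\subset K_\ell$ from Lemma \ref{l-slice}, with $\ell\to\infty$ and $\varepsilon=1/\ell$. Let $Y_\ell$ be the double of $K_\ell$. Folding retracts $Y_\ell$ onto $K_\ell$, so $[N_\ell]\neq0$ in $H_3(Y_\ell;\R)$. Give $Y_\ell$ a smooth metric $g_\ell$ that equals $g$ on the $(\ell-1)$-neighborhood of $N_\ell$.

Choose $r_\ell\to0$ so fast that the manifolds $(Y_\ell,r_\ell^{-2}g_\ell)$ converge smoothly to $\R^n$ for every choice of base points. Mollify a function of the distance to $N_\ell$, using the bounded geometry of $\tilde X$. This gives $\varrho:Y_\ell\to[r_\ell,1]$ with
\begin{equation*}
\varrho=1\text{ on }N_\ell,\qquad \varrho=r_\ell\text{ at distance}\geq\ell/2,\qquad |\nabla^j\varrho|\leq C_j/\ell\ \text{ for }j\geq1 .
\end{equation*}
Put $\hat g_\ell=\varrho^{-2}g_\ell$. The inclusion of $N_\ell$ in $(Y_\ell,\hat g_\ell)$ is isometric. By Theorem \ref{t-three}, there is a minimal surface $V_\ell$ in $(Y_\ell,\hat g_\ell)$ of area at most $24\pi/(6-1/\ell)$. We may take its support to be connected. Choose a point $y_\ell$ in the support.

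With respect to $\hat g_\ell$, all derivatives of $\log\varrho$ are $O(1/\ell)$. So a subsequence of $(Y_\ell,\hat g_\ell,y_\ell)$ converges smoothly. The limit is $(\tilde X,c^{-2}g)$ if $\varrho(y_\ell)\to c\in(0,1]$, and it is $\R^n$ if $\varrho(y_\ell)\to0$.

By the monotonicity formula, the supports of the $V_\ell$ have uniformly bounded diameter, and their areas are bounded below. By Allard's compactness theorem, they subconverge to a compactly supported minimal surface of area at most $4\pi$ in the limit. Euclidean space has no such surface. So the limit is $(\tilde X,c^{-2}g)$, and the area with respect to $g$ is at most $4\pi c^2\leq4\pi$. Projecting to $X$ gives $\A(X)\leq4\pi$.

It remains to verify the hypothesis on $\tilde X$ in the three cases.

(i) If $\pi_1(X)$ is infinite, then $\tilde X$ has infinite diameter. So it contains large $1$-cubes.

(ii) Suppose no square in $\tilde X$ has opposite sides at distance at least $L$. Fix $o\in\tilde X$. Let $x,y$ lie in one component of the annulus $\{r<d(o,\cdot)<r+2\}$, where $r\geq L+2$. Form a loop from an arc joining $x$ to $y$ in the annulus and from minimizing geodesics to $o$. It bounds a disk.

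Divide the loop into four sides: the arc, the two geodesic segments of length $L+2$ that end at $x$ and $y$, and the rest. The arc and the rest are at distance at least $L$. So the two segments are at distance less than $L$, and $d(x,y)\leq3L+4$. Thus the components of the distance spheres about $o$ have bounded diameter. By \cite{CLL}, this implies that $\pi_1(X)$ is virtually free.

(iii) Let $X$ retract onto $Z^k$, and give $Z$ a metric of nonpositive curvature. The retraction lifts to a map $\tilde X\to\tilde Z$ that is Lipschitz at large scales and is the identity on a copy of $\tilde Z$. The exponential map of $\tilde Z$ does not decrease distances. So the images of large Euclidean cubes are large $k$-cubes in $\tilde X$. \qed

\medskip

Since $\lambda\geq\min R$, Theorem A is case (i) of Theorem B.

\end{document}
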